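# Zeta functions of Hilbert modular varieties over the Galois closure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the tensor product of any number of cohomological Hilbert modular forms is automorphic, with no regularity assumption on the product. This gives the Hasse–Weil conjecture for Hilbert modular varieties of every dimension over the Galois closure of the totally real field, and for arbitrary products of elliptic curves over $\mathbb Q$.

## 1. Introduction

In [Ka], Kassaei proved a modularity lifting theorem in parallel weight one, where the Galois representations have a repeated Hodge–Tate weight. Classicality theorems of this kind are available for weights of multiplicity two. The cohomology of a Hilbert modular variety of dimension $g$ lies far outside this range. Over the Galois closure of the totally real field, it is made of tensor products of $g$ two-dimensional representations [BL], and the weights have multiplicities $\binom gi$.

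Meromorphic continuation for such products with $g\le 4$ follows from Ramakrishnan's theorem [Ra] and Rankin–Selberg theory. If the weights of the product happen to be distinct, it follows from potential automorphy [BLGGT], and some regular products are known to be automorphic [AD]. Powers of a single form are covered by Newton and Thorne [NT]. We know of no general result for five or more forms of weight two. We prove:

**Theorem 1.1.** *Let $L$ be a totally real or CM field. For $1\le i\le k$, let $f_i$ be a cuspidal Hilbert eigenform over a totally real subfield of $L$, with weights $\ge2$ and of the same parity. Then $\bigotimes_i\rho_{f_i}|_{G_L}$ is automorphic. More precisely, there is an isobaric automorphic representation of $\mathrm{GL}_{2^k}(\mathbb A_L)$ whose parameter at every place is the tensor product of the restricted parameters of the $f_i$.*

Let $B$ be a quaternion algebra over a totally real field $F$, split at a nonempty set $\Sigma$ of real places and ramified at the others. Let $X$ be the minimal compactification of an associated Shimura variety, of any level. For $B=M_2(F)$ this is a Hilbert modular variety. Write $H^i$ for the semisimplification of its $\ell$-adic intersection cohomology.

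**Theorem 1.2.** *Let $L$ be a totally real or CM field containing $\sigma(F)$ for all $\sigma\in\Sigma$. Then each $L(s,H^i|_{G_L})$ is a product of shifted standard $L$-functions of cuspidal representations. In particular, it has a meromorphic continuation and the expected functional equation. The order of the pole of $L(s,H^{2i}|_{G_L})$ at $s=i+1$ is $\dim H^{2i}(i)^{G_L}$, as predicted by Tate.*

**Corollary 1.3.** *The same conclusions hold, over $\mathbb Q$ and over every totally real or CM field, for any product of elliptic curves, modular curves $X_1(N)$, and abelian varieties of $\mathrm{GL}_2$-type defined over $\mathbb Q$.*

*Remark 1.4.* If $F/\mathbb Q$ is Galois and $\Sigma$ has trivial stabilizer, Theorem 1.2 applies over the reflex field. For Hilbert modular varieties the reflex field is $\mathbb Q$, and we do not obtain the conjecture there. That would require the Asai transfer, and cyclic descent does not identify the parameters at inert primes.

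The proof has three parts. In §2 we establish non-solvable base change for conjugate self-dual cohomological forms of odd rank. We join any such form to an induced one by congruences, using the connectedness of the spectrum of a Hecke algebra. In §3 we prove a converse theorem for $\mathrm{GL}_n$ that uses only twists by these forms on $\mathrm{GL}_{2n+1}$. We then apply the converse theorem twice. In §4 it turns potential automorphy into automorphy. In §5 it adds one factor at a time to a tensor product: if the twisting form $\tau$ has widely spaced weights, then $f_k\otimes\tau$ is regular, hence automorphic, and the twisted $L$-function is of Rankin–Selberg type.

Chains of congruences and auxiliary primes forcing large image come from Khare–Wintenberger [KW] and Khare–Larsen–Savin [KLS]. Their use for base change is due to Hida–Maeda and Dieulefait [Di]. The connectedness argument is modelled on Mazur's [Ma, II.10]. The Poincaré series in §3 are those of Flicker's relative trace formula, with the archimedean test functions of [FJ] and [KK]. The use of Brauer's theorem follows Taylor, and the patching in §5 follows Blasius–Ramakrishnan.

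## 2. Congruences and Base Change

### 2.1. Notation and lifting theorems

CM fields are totally imaginary, and $K^+$ is the maximal totally real subfield of $K$. We call $K$ *allowed* if it contains no root of unity of odd order $>1$.

We use the terminology of [BLGGT], including the relation $\sim$ of lying on a common component of a local lifting ring. RACSDC means regular algebraic, conjugate self-dual, cuspidal. The representations $r_\iota(\pi)$ satisfy local-global compatibility at all finite places [Ca]. *Weight zero* means Hodge–Tate weights $0,\dots,m-1$. We freely use solvable base change and descent [BLGGT, Lemma 2.2.2].

Let $m\ge3$ be odd, $E$ an allowed CM field, and $\pi$ RACSDC on $\mathrm{GL}_m(\mathbb A_E)$. Let $r$ be an almost everywhere unramified $\ell$-adic representation with $r^c\cong r^\vee\epsilon^{1-m}$ and $\bar r\cong\bar r_\iota(\pi)$. Then $r$ is automorphic in each of the following cases.

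* **(L1)** $\ell>2m+2$, $\bar r|_{G_{E(\zeta_\ell)}}$ is irreducible, and $r$ and $r_\iota(\pi)$ are regular and potentially diagonalizable above $\ell$ [BLGGT, Theorem 4.2.1]. Fontaine–Laffaille representations are potentially diagonalizable.
* **(L2)** $\ell$ and $\bar r$ are as in (L1), and at every finite place $r\sim r_\iota(\pi)$ after a finite extension [BLGGT, Theorem 2.3.1].
* **(L3)** $r$ is ordinary and $\pi$ is $\iota$-ordinary. The image of $\bar r$ has a normal subgroup $H\subset\bar r(G_{E(\zeta_{4\ell})})$ of index prime to $\ell$, whose regular semisimple elements span $M_m(\bar{\mathbb F}_\ell)$, and $H^1(H,-)$ vanishes on $\bar{\mathbb F}_\ell$, $\mathrm{ad}$ and $\mathrm{ad}/\bar{\mathbb F}_\ell$. For odd $\ell$, see [Th1, Theorem 9.1] and [Th2, Corollary 7.3]. For $\ell=2$, this is the $R=\mathbb T$ theorem of [BCGP, §5] after the usual solvable base change.

We need two more results.

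* **(L4)** Suppose $\ell$, $\bar r$ and $\pi$ are as in (L1). Let $S$ be a finite set of places split over $E^+$, containing those above $\ell$ and those where $\pi$ ramifies. Prescribe local lifts of $\bar r$ at $S$, compatibly with conjugate duality, regular and potentially diagonalizable above $\ell$. Then $\bar r$ arises from a RACSDC representation which is unramified outside $S$ and is $\sim$ to these lifts at $S$ [BLGGT, Theorem 4.4.1].
* **(L5)** A regular compatible system of irreducible representations over a number field $E$ is residually irreducible over $E(\zeta_\ell)$ for a set of $\ell$ of density one [BLGGT, Proposition 5.3.2].

**Theorem 2.1.** *Let $K\subset M$ be allowed CM fields, $m\geq 3$ odd, and $\pi$ RACSDC on $\mathrm{GL}_m(\mathbb A_K)$. If $r_\iota(\pi)|_{G_M}$ is irreducible for all $\iota$, then it is automorphic.*

### 2.2. Generic types

Let $\omega$ be the Teichmüller lift of the mod $q$ cyclotomic character.

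**Lemma 2.2.** *There is a nonconstant $P\in\mathbb Z[X_1,\dots,X_m]$ with the following property. Let $q$ be prime, $0\le a_i<q-1$, and $P(a)\not\equiv0\pmod q$. Consider two potentially crystalline representations of $G_{\mathbb Q_q}$ of weight zero and inertial type $\bigoplus\omega^{a_i}$, with the same semisimplified reduction. They become $\sim$ over a finite extension.*

*Proof.* Changing the lattice is harmless [BLGGT, Lemma 1.4.1], so we may assume that both reduce to one semisimple $\bar\rho$. It suffices to prove that the lifting ring $R$ of this weight and type is geometrically irreducible.

We use [LLHLM, Theorem 7.3.2]. Under a polynomial genericity condition, depending only on $m$ and the ramification index $e$ of the coefficients, $R$ is a domain. Moreover, up to formal variables, it is a completed local ring of a flat projective local model.

The degrees of these models are bounded in terms of $m$. So the multiplicity of the special fibre of $R$, and hence the number of geometric components, is at most a constant $c$. If $q>c$, inertia permutes these components through a tame quotient of order dividing $c!$. They are therefore all defined over a coefficient ring with $e=c!$. Impose the genericity conditions for $e=1$ and $e=c!$, for every ordering of the $a_i$, together with $q\nmid c!$. ∎

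Put $N=\deg P+1$. For a character $\psi$ of $\mathbb F_q^\times$ of order $t^N$, and integers $c_2,\dots,c_m$, put
$$\theta(\psi)=\psi\oplus\psi^{t^{N-1}c_2}\oplus\dots\oplus\psi^{t^{N-1}c_m}.$$

**Lemma 2.3.** *For every large prime $t$ there are $c_i$, distinct modulo $t$, such that Lemma 2.2 applies to $\theta(\psi)$ for every large prime $q\equiv1\pmod{t^N}$ and every $\psi$ of order $t^N$.*

*Proof.* Let $d=\deg_{X_1}P$, and let $P^*$ be the top homogeneous part of the coefficient of $X_1^d$. Choose distinct $c_i$ with $P^*(c)\not\equiv0\pmod t$.

The exponents of $\theta(\psi)$ are $a_i=(q-1)x_i$, with $x_i\in t^{-N}\mathbb Z\cap[0,1)$. Here $v_t(x_1)=-N$, and $tx_i\equiv kc_i\pmod t$ for $i\ge2$ and some unit $k$. The term $x_1^dP^*(x)$ has strictly smaller $t$-adic valuation than the remaining terms of $P(-x)$, so $P(-x)\ne0$. There are finitely many possible $x$, and $a\equiv-x\pmod q$. ∎

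### 2.3. Reduction to a single space of forms

Let $K'/K$ be a solvable tower of CM fields. We call a RACSDC representation over $K'$ *good* if its Galois representation is automorphic over $MK'$. This does not depend on $\iota$.

Auxiliary extensions with prescribed completions come from [CHT, Lemma 4.1.2]. We take them linearly disjoint from the fields cut out by the residual representations in use. We also keep $MK'$ allowed. For this, make one further prime $q_0$ split completely in $MK'$, and impose disjointness from the field of $(q_0-1)$-th roots of unity.

Put $\pi_1=\pi$. Let $\pi_2$ be a RACSDC representation induced from a character of a cyclic CM extension of $K$ of degree $m$, disjoint from $M$. It is good, and it is irreducible over $M$ by regularity.

We modify both representations three times using (L4), keeping their names. Each time, we work modulo a large prime which splits completely in the base field, lies in the Fontaine–Laffaille range, and satisfies (L5) over the compositum with $M$. By (L1), no modification affects goodness.

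**Step 1.** Work modulo $\ell_1$. Choose $K'$ of degree $>4m^3+2$ such that all ramified places split over $K'^+$. Require also that the residual representations and $\bar\epsilon$ be trivial above $\ell_1$ and at one other split place. Prescribe $1\oplus\epsilon^{-1}\oplus\dots\oplus\epsilon^{1-m}$ above $\ell_1$, and a Steinberg lift at the other place. Now both $\pi_i$ have weight zero, and their Galois representations are irreducible on every open subgroup.

**Step 2.** Work modulo $\ell_2$. Let $K^\sharp$ be the Galois closure over $\mathbb Q$ of the field cut out over $MK'(\zeta_{\ell_2})$ by the residual representations. We construct $K_1/K'$, unramified at $\ell_2$, and a finite set of primes $S\not\ni\ell_2$ such that:

* $S$ contains the primes $\le m^2$, and those at which $MK_1$, $\pi_1$ or $\pi_2$ ramifies;
* every place of $K_1^+$ above $S$ splits completely in $K^\sharp K_1$.

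A first solvable extension arranges the second condition at the primes known in advance. It may ramify at a set $R$ of new primes, which are unramified in $K^\sharp$. It suffices to compose it with a real cyclic field of prime conductor $p'$, such that $p'$ splits completely in $K^\sharp$ and the primes of $R$ have sufficiently divisible residue degree.

Such a field exists. By Kummer theory, the Galois group of $K^\sharp(\mu_{2D},R^{1/D})/K^\sharp(\mu_{2D})$ has index in $\mu_D^R$ bounded independently of $D$. Take $D$ very divisible, and choose a large $p'$ whose Frobenius has sufficiently divisible order in each coordinate. Then take the subfield of $\mathbb Q(\zeta_{p'})$ of degree $D$. It is totally ramified at $p'$ and $D<p'-1$, so disjointness and allowedness are preserved.

Fix a place $u$ of $K_1$, split over $K_1^+$ and prime to $S$. There are finitely many monic polynomials of degree $m$ over $K_1$ with denominators dividing $\mathbf N(u)^m$ and all archimedean roots on the unit circle. Add to $S$ three new primes $p_0,p_1,p_2$ which split completely in $K^\sharp K_1$ and in the splitting fields of these polynomials. Now make both $\pi_i$ unramified twists of Steinberg at all places above $S$, and unramified elsewhere.

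**Step 3.** Let $\Omega/K_1$ be a finite Galois extension, unramified outside $S$, containing $M$ and all extensions of degree $\le m$ unramified outside $S$. Let $h$ be the class number of $K_1$ and $\delta=[K_1:\mathbb Q]$. For $w\mid p_0p_1p_2$, choose a generator $\beta_w$ of $w^h$, with $\beta_{\bar w}=\bar\beta_w$. Consider the finitely many numbers
$$p_0^{bh}\prod_\sigma\sigma(\beta_w)^{n_\sigma},\qquad w\mid p_0,\quad |b|,|n_\sigma|\le m^3,\tag{2.1}$$
where $\sigma$ runs over the embeddings of $K_1$. Choose $C>\max S$ so that any of them which is $\equiv1$ modulo a prime of characteristic $>C$ equals $1$. For $i=1,2$, choose a set $W_i$ of representatives for the conjugate pairs of places above $p_i$, and number its elements $j_w=1,\dots,\delta/2$.

We choose, in this order, a large prime $t_1$, a set $Q_1$, a large prime $t_2$, and a set $Q_2$. Each $Q_i$ is a finite set of places of $K_1$ of degree one, with distinct large residue characteristics $q\equiv1\pmod{t_i^N}$. Each $\mathfrak q\in Q_i$ carries a character $\psi_{\mathfrak q}$ of order $t_i^N$. We require:

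1. $t_1,t_2>C^\delta$. The residue characteristics of $Q_1$ satisfy $q^\delta<t_2$, and those of $Q_2$ are primitive roots modulo $t_1$.
2. The Frobenius elements of $Q_i$ meet every conjugacy class of $\mathrm{Gal}(\Omega/K_1)$.
3. $\psi_{\mathfrak q}(\beta_w)=1$, except at one place $\mathfrak q_i\in Q_i$ and for $w\in W_i$. There $\psi_{\mathfrak q_i}(\beta_w)=\zeta_i^{j_w}$, with $\zeta_i$ of order $t_i^N$.

Chebotarev's theorem allows this. Indeed, the $\beta_w$ are independent modulo $t_i$-th powers, and every nontrivial Galois subextension of their Kummer field over $K_1$ ramifies at $t_i$.

An unramified mod $t_i$ representation at $\mathfrak q\in Q_i$ has a lift of type $\theta(\psi_{\mathfrak q})$. To see this, lift Frobenius to a matrix with distinct eigenvalues whose differences have very small valuation. Then let a generator of tame inertia act by the appropriate Lagrange polynomial in this matrix.

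Apply (L4) modulo $t_1$, and then modulo $t_2$. Both $\pi_i$ now lie in the set $\mathcal S$ of RACSDC representations over $K_1$ of weight zero which are:

* unramified twists of Steinberg above $S$;
* of type $\theta(\psi_{\mathfrak q})$ at $\mathfrak q\in Q=Q_1\cup Q_2$, and of the dual type at $\bar{\mathfrak q}$;
* unramified elsewhere.

It remains to show that if one member of $\mathcal S$ is good, then all are.

### 2.4. Residual images

Let $\bar r$ be the mod $\ell$ representation of a member of $\mathcal S$, for any $\ell$ and $\iota$.

**Lemma 2.4.** *The representation $\bar r$ is irreducible.*

*Proof.* Suppose $\bar r_1$ is a constituent of dimension $a<m$, and put $\chi=(\det\bar r_1)^m(\det\bar r)^{-a}$. At a place $w\nmid\ell$ above $S$, this character is unramified, with Frobenius value $\mathbf N(w)^{b_w}$ and $|b_w|\le m^3$. If $\mathfrak q_i\nmid\ell$, its restriction to inertia at $\mathfrak q_i$ is $\psi_{\mathfrak q_i}^y$, with $y\equiv m-a$ or $-a\pmod{t_i}$. In particular, $t_i\nmid y$.

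Suppose first that $\ell\le C$ or that $\ell$ lies below $Q$. By (1), there is an $i$ with $\ell\ne p_i$ and $t_i\nmid\ell^k-1$ for all $k\le \delta$. The $t_i$-primary part of $\chi$ then ramifies only at $Q_i$ and its conjugates, and it is trivial at the places above $p_i$. Reciprocity for $\beta_w$, with $w\in W_i$, contradicts (3).

For the other $\ell$, Fontaine–Laffaille theory and reciprocity give, for $w\mid p_i$,
$$p_i^{b_wh}\prod_\sigma\sigma(\beta_w)^{n_\sigma}\prod_{\mathfrak q\in Q\cup\bar Q}\chi_{\mathfrak q}(\beta_w)=1\quad\text{in }\bar{\mathbb F}_\ell,$$
with $|n_\sigma|\le m^3$ independent of $w$. Taking $w\mid p_0$ shows that a number (2.1) equals $1$. Comparing valuations, all $n_\sigma$ are equal.

Choose $i\in\{1,2\}$ with $t_i\ne\ell$. Since $|W_i|>2m^3+1$, two distinct places $w,w'\in W_i$ have $b_w=b_{w'}$. Dividing their relations gives $\zeta_i^{y(j_w-j_{w'})}=1$, a contradiction. ∎

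**Lemma 2.5.** *If $\ell\notin S$, then $\bar r$ is irreducible over $MK_1(\zeta_\ell)$. If $\ell\in S$, then $\bar r|_{G_{MK_1}}$ satisfies the image condition of (L3).*

*Proof.* Suppose $\bar r$ permutes the summands of a direct sum decomposition. Let $\mathfrak q\in Q_i$, with $\mathfrak q\nmid\ell$ and $\ell\ne t_i$. The first $m$ powers of a generator of inertia at $\mathfrak q$ all have distinct eigenvalues. So inertia fixes each summand, and each summand is a sum of inertial eigenlines. Frobenius commutes with inertia, so it also fixes each summand. By (2), the decomposition is trivial whenever the permutation action factors through $\mathrm{Gal}(\Omega/K_1)$.

Let $\ell\notin S$. The restriction of $\bar r$ to $G_\Omega$ is multiplicity free, as one sees on a suitable inertia group. It is therefore irreducible by Clifford theory and the preceding paragraph. If it were reducible over $\Omega(\zeta_\ell)$, it would be invariant under twisting by some $\bar\epsilon^a\ne1$ of order dividing $m$. Since $\ell>m^2$, we may take $m\le a\le\ell-1-m$. But at some place above $\ell$ the representation is Fontaine–Laffaille of weight zero. Its inertial characters have digits in $[0,m-1]$, and no two of them differ by $\bar\epsilon^a$.

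Let $\ell\in S$. The field defined by the stabilizer of a summand has degree $\le m$ and is unramified outside $S$. So $\bar r$ is primitive. Its image contains $\mathrm{diag}(\zeta,1,\dots,1)$ with $\zeta$ of order $t_1$. The normal subgroup generated by this element is isotypic, hence irreducible. By the classification of irreducible groups generated by homologies of large order [Wa], [ZS], it lies between $H=\mathrm{SL}_m(k)$ or $\mathrm{SU}_m(k)$ and the normalizer of $H$. Here $k$ is a finite field whose size tends to infinity with $t_1$. Thus $H$ is normal in the image, of index prime to $\ell$. It is perfect and has no proper subgroup of small index, so it lies in $\bar r(G_{MK_1(\zeta_{4\ell})})$.

A nonzero function on a finite group, whose translates span a space of dimension $D$, is nonzero on at least a fraction $1/D$ of the group. The proportion of regular semisimple elements of $H$ tends to $1$. Hence they span the matrix algebra. The trace of a first-order deformation of $H$ is constant on these elements, hence everywhere, so $H^1(H,\mathrm{ad})=0$. Finally, $H^1(H,\bar{\mathbb F}_\ell)=H^2(H,\bar{\mathbb F}_\ell)=0$, since $H$ is perfect with Schur multiplier of order prime to $\ell$. ∎

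**Corollary 2.6.** *If two members of $\mathcal S$ have isomorphic residual representations for some $\iota$, and one is good, then so is the other.*

*Proof.* If $\ell\in S$, use (L3), since Steinberg representations of weight zero are ordinary [Ge, §5]. If $\ell\notin S$ does not lie below $Q$, use (L1).

If $\ell$ lies below $Q$, use (L2). At $\mathfrak q,\bar{\mathfrak q}\mid\ell$, its hypothesis follows from Lemmas 2.2 and 2.3. At the other places above $\ell$, the Fontaine–Laffaille ring is smooth. Above $S$, the Steinberg ring is irreducible after a finite extension [Ta, §3]. Elsewhere both representations are potentially unramified. ∎

### 2.5. Connectedness

Let $G/K_1^+$ be the totally definite unitary group attached to a division algebra of degree $m$, which is division at every place above $S$, with $G$ quasi-split at the other finite places. It exists because $m$ is odd [CHT, §3.3]. Let $\mathcal K$ be maximal compact above $S$ and hyperspecial elsewhere. Let $\varrho$ be the representation of $\mathcal K$ given by the principal series of the groups $\mathrm{GL}_m(\mathbb F_q)$ attached to the $\theta(\psi_{\mathfrak q})$. It is irreducible on $\mathcal K\cap G^{\rm der}$.

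By base change and descent ([CL], [HT, VI.2], [CHT, §3.3]), the Hecke eigensystems in the space of algebraic modular forms of type $\varrho$ are exactly those of $\mathcal S$.

Let $\mathcal O$ be the ring of integers of a CM field containing the character values and the eigenvalues. Let $\Lambda$ be the induced $\mathcal O$-lattice in $\varrho$, with its invariant totally positive hermitian form. Let $\mathcal M$ be the module of $\Lambda$-valued forms, and $\mathbb T\subset\mathrm{End}\,\mathcal M$ the Hecke algebra over $\mathcal O$ at the unramified split places.

Write the standard Hecke operator at $u$ as $Tf(g)=\sum_if(gh_i)$. We claim that the $gh_i$ lie in distinct classes of $Y=G(K_1^+)\backslash G(\mathbb A^\infty)/\mathcal K$. A rational element relating two of them has one of the characteristic polynomials of Step 2. This polynomial splits above $p_0$, where the algebra is division, so the element is central. It is then a unit at $u$, which proves the claim. Likewise all stabilizers are central, and they act trivially on $\Lambda$ since $\mathcal M\neq0$. Hence $\mathcal M$ is the orthogonal sum $\bigoplus_{y\in Y}\Lambda$.

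*Proof of Theorem 2.1.* By Corollary 2.6, the projector $\mathbf e$ onto the good eigenspaces belongs to $\mathbb T$. It is self-adjoint, so $\mathcal M=\mathbf e\mathcal M\perp(1-\mathbf e)\mathcal M$. By Eichler's theorem, a positive definite lattice has a unique orthogonal decomposition into indecomposable sublattices. Applied to the trace form, this shows that $\mathbf e$ preserves each summand $\Lambda$. Thus $(\mathbf ef)(g)=E(g)f(g)$ for a function $E$ with values in $\mathrm{End}\,\Lambda$.

Since $\mathbf e$ commutes with $T$, the claim gives $E(gh_i)=E(g)$. So $E$ is right invariant under the local group at $u$, and then under $G^{\rm der}(\mathbb A^\infty)$ by strong approximation. By Schur's lemma it is scalar. Hence it is a linear combination of automorphic characters of $G$.

No member of $\mathcal S$ has a self-twist, so distinct characters carry an eigenform $f$ to distinct eigenspaces. As $\mathbf ef\in\{0,f\}$, the function $E$ is constant. Since $\pi_2$ is good, $\mathbf e=1$. ∎

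## 3. A Converse Theorem

### 3.1. The statement

Let $K$ be any CM field, $F=K^+$, and $\mathbb A=\mathbb A_K$. A completed $L$-function is *nice* if it is entire, is bounded in vertical strips, and satisfies its functional equation.

**Theorem 3.1.** *Let $\Pi=\bigotimes\Pi_w$ be an irreducible admissible representation of $\mathrm{GL}_n(\mathbb A)$ with unitary generic components. Assume:*

1. *A partial $L$-function $L^T(s,\Pi\times\tilde\Pi)$ converges absolutely for $\mathrm{Re}\,s>1$, and continues to a neighbourhood of $s=1$ with at most a simple pole.*
2. *There are a constant $C_0$ and an infinite set $\mathcal Q$ of places split over $F$ with the following property. If $\tau$ is RACSDC on $\mathrm{GL}_{2n+1}(\mathbb A)$, is supercuspidal at a place of $\mathcal Q$, and has all gaps between its Hodge–Tate weights $>C_0$, then $L(s,\Pi\times\tau)$ is nice.*
3. *For every Hecke character $\chi$, $L(s,\Pi\otimes\chi)$ is meromorphic and satisfies its functional equation.*

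*Then $\Pi$ is cuspidal automorphic.*

### 3.2. Poincaré series

Put $m=2n+1$ and $V=K^m=V_1\oplus Ke\oplus V_3$, where $e=e_{n+1}$ and $\dim V_1=\dim V_3=n$. Put $G=\mathrm{GL}(V)$ and $G_n=\mathrm{GL}(V_1)$, and let $P$ be the stabilizer of $e$. Fix a nontrivial character $\psi$ of $\mathbb A/(K+\mathbb A_F)$.

Let $N\subset G$, $N_1\subset G_n$ and $N_3\subset \mathrm{GL}(V_3)$ be the upper unipotent groups. Let $N'\subset P$ be the upper unipotent group for the ordering $(e,V_3,V_1)$. Each carries the standard generic character, again written $\psi$. Let $u(x)$ be the unipotent element attached to $x\in\mathrm{Hom}(V_3,V_1)$.

For a cusp form $\varphi$, let $W_\varphi$ and $W^*_\varphi$ be its Whittaker coefficients along $N$ and $N'$. For $W$ in the $\bar\psi$-Whittaker model of $\Pi$, and $\alpha\in C_c^\infty(\mathbb R_{>0})$, put
$$Z(\varphi)=\int W_\varphi(g)W(g)\alpha(|\det g|)\,dg,\qquad Z^*(\varphi)=\iint W^*_\varphi(u(x)g)W(g)\alpha(|\det g|)\,dx\,dg,$$
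where $g$ runs over $N_1(\mathbb A)\backslash G_n(\mathbb A)$. With $|\det g|^{s-(n+1)/2}$ in place of $\alpha$, these are the Euler products of the two sides of the local functional equations [JPSS], [J]. If the constituents of $\varphi$ are as in (2), Mellin inversion and a shift of contour give, as in [CPS],
$$Z(\varphi)=Z^*(\varphi).\tag{3.1}$$

Let $S=\{s\in G:s\bar s=1\}$, a variety over $F$ with the action $h\cdot s=hs\bar h^{-1}$. Put $S'=S\cap P$. Let $S^\circ$ be the open set on which the lower left $n\times n$ block $A$ is invertible. By the Bruhat decomposition, its points are uniquely of the form $u\cdot\sigma(A,\zeta)$, with
$$u=\begin{pmatrix}1&z&x\\&1&b\\&&1\end{pmatrix}\in U,\qquad\sigma(A,\zeta)=\begin{pmatrix}&&\bar A^{-1}\\&\zeta\\A\end{pmatrix},\qquad\zeta\bar\zeta=1 .$$
In these coordinates, $S'\cap S^\circ$ is given by $z=0$ and $\zeta=1$.

Fix a place $\mathfrak q$ of $F$ below $\mathcal Q$. Fix also an inert place $v$ at which $\psi$ is unramified, with uniformizer $\varpi$. We use test functions $f=\bigotimes f_w$ on $S(\mathbb A_F)$ of the following kind.

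* At finite places, $f_w\in C_c^\infty(S_w)$, and almost always $f_w$ is the characteristic function of the integral points.
* $f_v$ is supported in $S_v^\circ$.
* $f_{\mathfrak q}$ lies in a fixed supercuspidal block of $C_c^\infty(S_{\mathfrak q})=C_c^\infty(\mathrm{GL}_m(F_{\mathfrak q}))$.
* At each infinite place, $f_w$ is invariant under the centre and is a $\mathrm U(m)$-finite vector in a fixed discrete series of $\mathrm{GL}_m(\mathbb C)/\mathrm{GL}_m(\mathbb R)$.

This symmetric space satisfies the rank condition of [FJ]. It therefore has discrete series for all sufficiently divisible and sufficiently regular integral parameters. If the parameter is far enough from the walls, their vectors are $O(\|s\|^{-a})$ for any prescribed $a$ [KK, Proposition 5.1]. We fix such a parameter, with gaps $>C_0$ and with $a$ large in terms of $n$ and $K$.

The series
$$\varphi_f(h)=\sum_{s\in S(F)}f(h^{-1}\cdot s)$$
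converges to an automorphic form. It is cuspidal because of $f_{\mathfrak q}$. Unfolding shows that its constituents are distinguished by $\mathrm{GL}_m(\mathbb A_F)$, hence conjugate self-dual [Fl]. They have the chosen infinitesimal character. So (3.1) applies to $\varphi_f$.

Let $f_j$ be obtained by multiplying $f_v$ by the characteristic function of $\{z\equiv0,\ \zeta\equiv1\bmod\varpi^j\}$, and put $\varphi_j=\varphi_{f_j}$. We will evaluate the limit of $Z^*(\varphi_j)$, and bound that of $Z(\varphi_j)$.

### 3.3. The limit

For $h\in P(\mathbb A)$, put
$$W_f^*(h)=\int_{N'(\mathbb A_F)\backslash N'(\mathbb A)}f(h^{-1}\nu^{-1}\cdot1)\bar\psi(\nu)\,d\nu .$$

**Proposition 3.2.** *As $j\to\infty$, $Z^*(\varphi_j)$ tends to*
$$B(f,\alpha,W)=\iint W^*_f(u(x)g)W(g)\alpha(|\det g|)\,dx\,dg .$$
*In particular, the limit depends only on the restriction of $f$ to $S'(\mathbb A_F)$.*

*Proof.* Only the restriction of $\varphi_j$ to $P(\mathbb A)$ matters. Since $P$ preserves $S'$, this restriction converges pointwise to $\varphi'(h)=\sum_{s\in S'(F)}f(h^{-1}\cdot s)$.

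A small compact open subgroup of $P_v$ preserves $\max(|z|,|\zeta-1|)$ on the support of $f_v$. So the restrictions of the $\varphi_j$ have a common level. They and their derivatives also have moderate growth uniformly in $j$. The usual integration by parts bounds all the $W_{\varphi_j}^*$ on $P(\mathbb A)$ by a single gauge, and the dual zeta integral of a gauge converges for $\mathrm{Re}\,s\ll0$ ([JPSS], [J]). Dominated convergence therefore applies.

It remains to compute $W^*_{\varphi'}$. We have $S'(F)=P(K)/P(F)$. Integrating along the first row of $N'$ kills every coset except those for which the second basis vector is rational modulo $e$. These are the cosets coming from the next mirabolic subgroup. By induction only the $N'(K)$-orbit of $1$ survives, and it gives $W_f^*$. ∎

**Proposition 3.3.** *The functional $B$ is not identically zero.*

*Proof.* For $\mathrm{Re}\,s\ll0$, its Mellin transform is a convergent Euler product of the integrals
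$$B_w(s)=\iint W^*_{f_w}(u(x)g)W_w(g)|\det g|^s\,dx\,dg .$$
It suffices to make each of finitely many factors nonzero as a function of $s$.

The map $f_w|_{S'_w}\mapsto W^*_{f_w}$ is injective. This follows by Fourier inversion, one row at a time: in each row, the nontrivial characters which are trivial on the $F_w$-points form one orbit under a group $\mathrm{GL}_i(F_w)$.

At a finite place $w\ne v$, the $W^*_{f_w}$ therefore form a nonzero $P_w$-module. Such a module contains all Whittaker functions of compact support modulo $N'_w$ [BZ, §5], so we can make $B_w\ne0$. At an infinite place, the same formula on $G_w$ gives the Whittaker model of our discrete series, and its zeta integrals do not all vanish [J].

At $v$, the first argument shows that $B_v(s)$ is nonzero on $C_c^\infty(S_v')\otimes\Pi_v$. We need it to be nonzero on functions supported in $S_v^\circ$. It is equivariant under
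$$H=(G_n\times N_3)\ltimes\mathrm{Hom}(V_3,V_1\oplus K_ve),$$
for the character given by $|\det|^{-s}$ on $G_n$ and by $\psi$ on the unipotent part. It suffices to show that $S'_v\setminus S_v^\circ$ supports such a functional for at most countably many $s$.

A point of $S'_v$ induces a conjugate-linear involution $c$ of $V'=V/K_ve$. We call objects fixed by $c$ *real*. The point lies outside $S^\circ_v$ exactly when $D=V_1\cap cV_1\ne0$. In that case, $D'=V_1+cV_1$ is a proper subspace of $V'$.

The Fourier transform along the fibres over $c$ replaces $S_v'$ by the space of pairs $(c,\xi)$, with $\xi\in V'$ real. An element $r\in\mathrm{Hom}(V',K_ve)$ now acts by $\psi(r(\xi))$. Equivariance forces $\xi\equiv e_{n+2}\pmod{V_1}$. By [BZ, §6], we may consider one $H$-orbit at a time, and apply Frobenius reciprocity.

We will use real automorphisms of $V'$ fixing $\xi$, lifted to $V$ through the splitting $V'=V_1\oplus V_3$. Such a lift differs from a real lift by an element $r$ with $r(\xi)=0$. So it acts on the fibre at $(c,\xi)$ only by a modulus factor.

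Suppose $\xi\notin D'$. The stabilizer contains $1+\lambda$ for every real map $\lambda:V'/(D+K_v\xi)\to D$. These elements induce all of $\mathrm{Hom}(V_1/D,D)$ in $G_n$, so the functional factors through a Jacquet module of $\Pi_v$. The stabilizer also contains the element acting by $\varpi$ on $D$ and trivially on a real complement containing $\xi$. This element has finitely many eigenvalues on the Jacquet module, and its modulus factors lie in a countable set. This leaves countably many $s$.

Suppose $\xi\in D'$. Let $i\ge n+2$ be maximal with $e_{n+2},\dots,e_i\in D'$, so that $i<m$. Choose a real linear form $\lambda$ on $V'/D'$ with $\lambda(e_{i+1})\ne0$. The real vectors of $D'$ surject onto $D'/V_1$. So for any $\kappa\in K_v$ there is a real $a\in D'$ with $a\equiv\kappa e_i\pmod{V_1}$. The unipotent element $1+\lambda(\cdot)a$ lies in the stabilizer and acts trivially on $V_1$. Its character value is $\psi(\kappa\lambda(e_{i+1}))$, which is not always $1$. This orbit therefore supports no functional. ∎

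### 3.4. The upper bound

For a row vector $y$, put
$$\hat f(A,\zeta;y)=\int_{U(\mathbb A)}f(u\cdot\sigma(A,\zeta))\,\psi(yz+b_1)\,du,$$
$$\Theta_f(g;y)=\int_{N_3(K)\backslash N_3(\mathbb A)}\bar\psi(\nu)\sum_{A,\zeta}\hat f(\nu^{-1}A\bar g,\zeta;y)\,d\nu ,$$
where $A$ and $\zeta$ are rational. The function $\Theta_f(\cdot\,;y)$ is left $G_n(K)$-invariant. Only $S^\circ(F)$ contributes to $W_{\varphi_f}$ on $G_n(\mathbb A)$. Unfolding $U$ shows that $W_{\varphi_f}(g)$ is the $N_1$-Whittaker coefficient of
$$g\mapsto|\det g|^{n+1}\,\Theta_f(g;e_ng).\tag{3.2}$$

Put $X=|\varpi|_{K_v}^{-jn}$, and let $1_j$ be the characteristic function of $\varpi^{-j}\mathcal O_{K_v}^n$. For large $j$,
$$\Theta_{f_j}(g;y)=X^{-1}1_j(y_v)\,\Theta'_j(g;y^v).$$
Here $\Theta_j'$ is defined by setting $z_v=0$ and $\zeta_v=1$ in $f_v$, and summing over $\zeta\equiv1\pmod{\varpi^j}$. Let $\Theta'$ be the part with $\zeta=1$, and put
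$$\Psi_{f,\alpha}(g;y)=\alpha(|\det g|)\,|\det g|^n\,\Theta'(g;y).$$
We extend $B$ and $\Psi$ linearly to finite sums of pairs $(f,\alpha)$.

The finite part of $y^v$ lies in a compact open subgroup $\Lambda$ determined by the level of $f$. Put $\Phi(y)=(1+\|y_\infty\|)^{-b}1_\Lambda(y)$, with $b>n[K:\mathbb Q]$ fixed.

**Proposition 3.4.** *Fix $W$, $\Lambda$, and a compact interval $J$ containing the support of $\alpha$. Then*
$$|B(f,\alpha,W)|^2\ll\int_{G_n(K)\backslash G_n(\mathbb A)}\int|\Psi_{f,\alpha}(g;y)|^2\,\Phi(y)^{-1}\,dy\,dg,$$
*with a constant depending only on these fixed data.*

*Proof.* We first find a majorant. Let $g$ lie in a Siegel set, with $|\det g|\in J$. The contributing points $s\in S^\circ(F)$ lie in a fixed lattice. The point at which $f_\infty$ is evaluated has norm $\gg\|s\|\,\|g\|^{-O(1)}$. It also has norm $\gg\|g\|^{\delta}$ for some $\delta>0$, because its lower left block is $\nu^{-1}A\bar g$ with $A$ an invertible lattice matrix. Integrating by parts in $z_\infty$, and using the decay of $f_\infty$, we bound the sum of the absolute values of the terms of $\Theta_j'$ by
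$$O\big(\|g\|^{-a'}\Phi(y)\big),\tag{3.3}$$
uniformly in $j$, with $a'$ as large as we need. In particular, $\Theta_j'\to\Theta'$.

Put $\Phi_j(y)=\Phi(y^v)1_j(y_v)$. We claim that
$$\int_{|\det g|\in J}|W(g)|^2\,\Phi_j(e_ng)\,dg\ll X.\tag{3.4}$$
For a fixed nonnegative Schwartz function $\Phi_0$, the integral $\int|W|^2\Phi_0(e_ng)|\det g|^sdg$ is a Rankin–Selberg integral. Its local factors are holomorphic at $s=1$ by unitarity, so by (1) it has at most a simple pole there. Positivity and convolution with a Fejér kernel show that the region $|\det g|\asymp1/X$ has mass $O(X)$. Translating by the centre, and summing dyadically in $\|y_\infty\|$, gives (3.4).

Apply Cauchy–Schwarz to $Z(\varphi_j)$ with the weight $\Phi_j(e_ng)$. Then apply Bessel's inequality to the Fourier expansion of (3.2) along the mirabolic subgroup of $G_n$. We obtain
$$|Z(\varphi_j)|^2\ll\int_{G_n(K)\backslash G_n(\mathbb A)}\frac1X\sum_{0\ne\eta\in K^n}1_j(\eta g_v)\,\frac{|\alpha(|\det g|)\,\Theta'_j(g;\eta g^v)|^2}{\Phi(\eta g^v)}\,dg .$$
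The normalized inner sums are Riemann sums for $|\det g|^{-1}\int dy$. By (3.3), we may pass to the limit. Now use (3.1) and Proposition 3.2. ∎

### 3.5. Proof of Theorem 3.1

Let $T$ be a finite set of finite places of $F$, not containing $\mathfrak q$, at which $f$ is supported in $S^\circ$. In the coordinates above, an element $g\in G_n(K_T)$ acts by
$$(gf)(z,b,x,A,\zeta)=f(g^{-1}z,b,g^{-1}x,A\bar g,\zeta).$$
Define $g*f$ by the same formula, but with $z$ left unchanged. The two functions agree on $S'$. Put $g*(f,\alpha)=(g*f,\alpha(|\det g|\,\cdot))$. Proposition 3.2 and the definition of $\Psi$ give
$$B(g*(f,\alpha),gW)=B(f,\alpha,W),\qquad\Psi_{g*(f,\alpha)}(h;y)=\Psi_{f,\alpha}(hg;y).\tag{3.5}$$

We first remove the dependence on $J$. Let $\omega$ be the central character of $\Pi_v$ evaluated at $\varpi$, and put $\Psi^\omega(g;y)=\sum_i\omega^i\Psi(g\varpi^i;y)$. Cut $\alpha$ by a partition of unity invariant under translation by $|\det\varpi|$, and move each piece into a fixed interval using (3.5). Proposition 3.4 then gives
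$$|B(f,\alpha,W)|\le C\,\|\Psi_{f,\alpha}^\omega\|,\tag{3.6}$$
with $C$ depending only on $W$ and $\Lambda$. The norm is that of $\mathcal H\,\hat\otimes\,L^2(\Phi^{-1}dy)$, where $\mathcal H$ is the $L^2$-space of functions on $G_n(K)\backslash G_n(\mathbb A)$ on which $\varpi$ acts by $\omega^{-1}$.

Fix data with $B\ne0$. Let $T$ be any finite set of finite places other than $v$ and $\mathfrak q$. Let $E_T$ be the projection of $\mathcal H$ onto its $\tilde\Pi_T$-isotypic part. We claim that
$$|B(f,\alpha,W)|\le C\,\|E_T\Psi_{f,\alpha}^\omega\|.\tag{3.7}$$

Multiply $f$ by the characteristic function of $|\det A|_T\ge\varepsilon$. By (3.3), this changes $\Psi$ by an amount tending to $0$ with $\varepsilon$. By (3.6), the same is true of $B$. So we may assume that $f$ is supported in $S^\circ$ at $T$.

Choose a level at $T$ fixing $W$ and $\Psi$. Let $I$ be the annihilator of $\tilde\Pi_T$ in the Hecke algebra of this level. By (3.5), for $\mathbf p\in I$, the data $(1+\mathbf p)*(f,\alpha)$ have the same value of $B$, and their function is $(1+\mathbf p)\Psi$. Since $I$ is a $*$-ideal, $(1-E_T)\Psi^\omega$ lies in the closure of $I\Psi^\omega$. So (3.6) implies (3.7).

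As $T$ grows, the projections $E_T$ decrease, and by (3.7) their limit is nonzero. The continuous spectrum has no simultaneous Hecke eigenvectors, and residual representations are not locally generic. Hence there is a cuspidal $\Pi'$ which agrees with $\Pi$ at all finite places not above $v$ or $\mathfrak q$. Changing $v$ and $\mathfrak q$, and using strong multiplicity one, we get agreement at all finite places.

By (3), the products of the archimedean $\gamma$-factors of $\Pi\otimes\chi$ and $\Pi'\otimes\chi$ now agree. So do the products of the archimedean $L$-factors, since their poles lie in $\mathrm{Re}\,s<1/2$. The character $(z/|z|)^a|z|_{\mathbb C}^t$, twisted by $(z/|z|)^k$, has $L$-factor $\Gamma_{\mathbb C}(s+t+|a+k|/2)$. Varying $k$ at one place at a time recovers all the pairs $(a,t)$. Thus $\Pi'\cong\Pi$. ∎

## 4. Descent

Let $L/K$ be a Galois extension of allowed CM fields, and let $M$ be an intermediate field with $\mathrm{Gal}(L/M)$ nilpotent. For unitary cuspidal representations $\Sigma$ over $M$ and $\pi$ over $K$, define $\mathrm{Ind}\,\Sigma$ and $\pi_M$ place by place, through the local Langlands correspondence. Their components are unitary and generic.

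**Lemma 4.1.** *Let $\mathfrak p$ be a place of $K$ which splits completely in $L$. Suppose that, at the places of $M$ above $\mathfrak p$, inertia acts on the parameter of $\Sigma$ by pairwise distinct scalar characters. Then $\mathrm{Ind}\,\Sigma$ is cuspidal automorphic.*

*Proof.* We apply Theorem 3.1 to $\Pi=\mathrm{Ind}\,\Sigma$. Condition (3) is clear.

For (2), take $\mathcal Q$ to consist of places split completely in $L$. Then $r_\iota(\tau)$ is irreducible over $M$, so $\tau_M$ is cuspidal by Theorem 2.1. The function $L(s,\Pi\times\tau)=L(s,\Sigma\times\tau_M)$ is nice, since the ranks differ.

For (1), Mackey's formula writes $L^T(s,\Pi\times\tilde\Pi)$ as a product over double cosets $g$. The factors are the Rankin–Selberg $L$-functions of $\Sigma$ and $\tilde\Sigma^g$ over the fields $M\cdot gM$. The required base changes exist by [AC], because subgroups of nilpotent groups are subnormal. For a nontrivial double coset, the two base changes have different inertial characters above $\mathfrak p$. They have no common constituent, so only the trivial double coset contributes a pole. ∎

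We use the following theorem of [CPS]. Let $S$ be a finite set of finite places. Consider a representation of $\mathrm{GL}_n$ with automorphic central character and an Euler product convergent in a half-plane. If its twists by all cuspidal representations of rank $<n$ unramified at $S$ are nice, then it agrees outside $S$ with an automorphic representation.

Recall also that an automorphic representation is a constituent of a representation induced from cuspidal ones. This *cuspidal support* is determined by almost all local components [JS].

**Lemma 4.2.** *If $\Sigma$ is everywhere tempered, then $\mathrm{Ind}\,\Sigma$ agrees with an automorphic representation outside one finite place.*

*Proof.* First let $\pi$ be unitary cuspidal over $K$. Choose $\mathfrak p$, split completely in $L$, at which $\pi$ is unramified. Choose a Hecke character $\eta$ of $M$ with distinct nontrivial inertial characters above $\mathfrak p$. If $\Sigma_0$ is cuspidal and unramified above $\mathfrak p$, then
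$$L(s,\pi_M\times\Sigma_0\eta)=L(s,\pi\times\mathrm{Ind}(\Sigma_0\eta))$$
is nice, by Lemma 4.1 and the ramification at $\mathfrak p$. So $\pi_M$ is automorphic away from $\mathfrak p$. Varying $\mathfrak p$, we obtain cuspidal representations $\sigma_i$ over $M$ such that $\pi_{M,w}$ is a constituent of the representation induced from the $\sigma_{i,w}$, for every $w$.

Now choose a place $\mathfrak p'$ of $K$ at which $L$ and $\Sigma$ are unramified, and a Hecke character $\eta'$ of $K$ ramified there. Let $\pi$ be unramified at $\mathfrak p'$. The functions $L(s,\sigma_i\times\Sigma\eta'_M)$ are nice, because of the ramification above $\mathfrak p'$. By multiplicativity of $\gamma$-factors,
$$L(s,\pi\times(\mathrm{Ind}\,\Sigma)\eta')=L(s,\pi_M\times\Sigma\eta_M')$$
satisfies its functional equation. Its partial $L$-function is entire of finite order. Its local factors have no poles in $\mathrm{Re}\,s\ge1/2$, since $\Sigma$ is tempered. The same holds for the dual, so the function is nice. Apply [CPS] again. ∎

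**Theorem 4.3.** *Let $K$ be any CM field. Every regular, polarizable, weakly compatible system of irreducible representations of $G_K$ is automorphic.*

Here the polarization is totally odd, as in [BLGGT].

*Proof.* By (L5) and [BLGGT, Theorem 4.5.1], some member $r$ becomes automorphic, and stays irreducible, over a finite Galois CM extension $L/K$.

Suppose first that $L$ is allowed. By Brauer's theorem, $1=\sum n_i\mathrm{Ind}_{M_i}^K\chi_i$, with $\mathrm{Gal}(L/M_i)$ nilpotent. By solvable descent, $r|_{G_{M_i}}$ corresponds to a cuspidal $\Sigma_i$, which we normalize to be unitary. It is tempered [Ca].

Apply Lemma 4.2 to each $\Sigma_i\chi_i$, and add the cuspidal supports with multiplicities $n_i$. We get a virtual sum $\sum m_j\pi_j$ of distinct cuspidal representations, whose Satake parameters are those of $r$, normalized. The $\pi_j$ are unitary, since their Satake parameters have absolute value one.

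Compute the order of the pole of $L^T(s,r\otimes r^\vee)$ at $s=1$, once over $K$ and once by Brauer's formula. This gives
$$\sum m_j^2=\sum_{\chi_i=1}n_i=1 .$$
So the virtual sum is a single cuspidal representation. Infinitesimal characters are additive in cuspidal supports, so it is regular algebraic after undoing the normalization. Thus $r$ is automorphic.

In general, choose a large prime $\ell_0\equiv3\pmod4$ at which $L$ and $r$ are unramified. Put $K'=K^+(\sqrt{-\ell_0})$ and $L'=L^+(\sqrt{-\ell_0})$. The field $L'$ is allowed: if $L'=L^+(\zeta_\ell)$, ramification forces $\ell=\ell_0$ and then $\ell_0-1\le2$.

Choose a polarizable algebraic character $\chi$ of $G_{KK'}$ whose weights make $r'=\mathrm{Ind}_{KK'}^{K'}(r\otimes\chi)$ regular. Over $L'$, the representation $r'$ is irreducible and automorphic [AC]. By the first case, it is automorphic over $K'$. Hence $r$ is automorphic, by [BLGGT, Lemmas 2.2.4, 2.2.1 and 2.2.2]. ∎

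## 5. The Main Result

### 5.1. Products of symmetric powers

Let $L$ be totally real. Let $\rho_1,\dots,\rho_k$ be the restrictions to $G_L$ of the representations attached to non-CM forms as in Theorem 1.1. Assume that no two are twists of each other. By Goursat's lemma, the projective image of every open subgroup of $G_L$ is Zariski dense in $\mathrm{PGL}_2^k$.

Each $\mathrm{Sym}^j\rho_i$ is automorphic over every CM field containing $L$, by Theorem 4.3. It is then automorphic over $L$ by quadratic descent.

**Proposition 5.1.** *Let $K$ be $L$ or a CM field containing $L$. For $j_1,\dots,j_k\ge0$, let $\Pi_K$ be the unitary representation whose local parameters are those of $\bigotimes_i\mathrm{Sym}^{j_i}f_i$, restricted to $K$. Then $\Pi_K$ is cuspidal automorphic.*

*Proof.* We argue by induction on $k$, and may assume $j_k>0$. Let $\Pi_0$ be the cuspidal representation given by the first $k-1$ factors. All local parameters are tempered.

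Suppose that $K$ is CM. We check the hypotheses of Theorem 3.1. Condition (3) holds because $L(s,\Pi_K\otimes\chi)$ is the Rankin–Selberg $L$-function of $\Pi_0$ and $\mathrm{Sym}^{j_k}f_k\otimes\chi$.

For (1), the Clebsch–Gordan formula writes $L^T(s,\Pi_K\times\tilde\Pi_K)$ as the product of the $L$-functions of
$$\bigotimes_i\big(\mathrm{Sym}^{2a_i}\rho_i\otimes\det\rho_i^{-a_i}\big),\qquad0\le a_i\le j_i .$$
By induction, each is the Rankin–Selberg $L$-function of two cuspidal representations. By the Zariski density above, these two are dual only when all $a_i=0$. So the pole is simple.

For (2), take $C_0$ larger than $j_k$ times every weight of $f_k$, and let $\tau$ be as in Theorem 3.1. The compatible system
$$r=\mathrm{Sym}^{j_k}\rho_k|_{G_K}\otimes r_\iota(\tau)$$
is regular and polarizable. It is also irreducible. Indeed, $r_\iota(\tau)$ is irreducible, since $\tau$ has a supercuspidal component. A nonscalar endomorphism of $r$ would therefore embed some $\mathrm{Sym}^{2a}\rho_k\otimes\det\rho_k^{-a}$, with $a>0$, in $\mathrm{End}\,r_\iota(\tau)$. But the latter has no nonzero Hodge–Tate weight of absolute value $\le C_0$.

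By Theorem 4.3, $r$ corresponds to a cuspidal representation $\Pi_r$, which we normalize to be unitary. Local-global compatibility gives
$$L(s,\Pi_K\times\tau)=L(s,\Pi_0\times\Pi_r),$$
with equality of all local $L$- and $\epsilon$-factors. The ranks of $\Pi_0$ and $\Pi_r$ differ, so this function is nice. This proves the CM case.

Now let $K=L$. Fix $K_1=L(\sqrt{-d_1})$, with quadratic character $\eta$. By [AC], $\Pi_{K_1}$ descends to a cuspidal representation $\Pi'$ over $L$. Let $K_2=L(\sqrt{-d_2})$ be another such field. The base change of $\Pi'$ to $K_2$ and the representation $\Pi_{K_2}$ have the same cuspidal base change to $K_1K_2$. So one of $\Pi'$ and $\Pi'\eta$ has base change $\Pi_{K_2}$.

Suppose $\Pi'$ differed from $\Pi_L$ at a finite place $w$, and $\Pi'\eta$ differed from it at a finite place $w'$. A field $K_2$ split at both places would give a contradiction. So we may assume that $\Pi'$ agrees with $\Pi_L$ at all finite places.

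At a real place, the two parameters agree on $\mathbb C^\times$. They can differ only in the multiplicities of $1$ and $\mathrm{sgn}$. By induction, all character twists of $\Pi_L$ satisfy their functional equations. As at the end of §3.5, the archimedean $L$-factors of these twists agree with those of $\Pi'$. Varying the signs of the character shows that the multiplicities agree. ∎

### 5.2. Proof of Theorem 1.1

Group the non-CM factors into twist classes over the maximal totally real subfield of $L$, and apply the Clebsch–Gordan formula. The product of the CM factors is a sum of representations induced from algebraic characters. Hence $\bigotimes\rho_{f_i}|_{G_L}$ is a direct sum of representations
$$\mathrm{Ind}_{L'}^L\Big(\chi\otimes\bigotimes_i\mathrm{Sym}^{j_i}\rho_i\Big),\tag{5.1}$$
where $\chi$ is an algebraic character, and $L'$ is $L$ or a multiquadratic CM extension of $L$. The local parameters decompose in the same way. Each term is automorphic, by Proposition 5.1 and quadratic automorphic induction [AC]. ∎

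### 5.3. Zeta functions

*Proof of Theorem 1.2.* We use the known description of the cohomology, due to Langlands, Brylinski–Labesse and Reimann; see [BL] and [Ne, §5]. Restricted to $G_L$, each $H^i$ is a sum of algebraic characters and of twists, by such characters, of representations $\bigotimes_{\sigma\in\Sigma}\rho_{f^\sigma}$. Here $f$ is a Hilbert eigenform of parallel weight two, and $f^\sigma$ is its transport to $\sigma(F)$. Theorem 1.1 gives the automorphy, and hence the continuation and the functional equation.

The $L$-function of a term (5.1) is that of a cuspidal representation over $L'$. For a summand of $H^{2i}(i)$, this representation is unitary. By the theorem of Jacquet and Shalika, its $L$-function is holomorphic and nonzero at $s=1$, unless the representation is the trivial character, in which case the pole is simple. By Frobenius reciprocity, this is exactly the case in which (5.1) has an invariant vector, and the invariants then form a line. ∎

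*Proof of Corollary 1.3.* The first cohomology of each factor is a sum of representations attached to newforms of weight two. For elliptic curves and abelian varieties of $\mathrm{GL}_2$-type, this follows from [KW] and a theorem of Ribet. By the Künneth formula, and by taking exterior powers, all the cohomology is a sum of character twists of tensor products of such representations. The preceding proof applies. ∎

## References

[AC] J. Arthur, L. Clozel, *Simple algebras, base change, and the advanced theory of the trace formula*, Ann. of Math. Studies 120, 1989.

[AD] S. Arias-de-Reyna, L. Dieulefait, *Automorphy of $\mathrm{GL}_2\otimes\mathrm{GL}_n$ in the self-dual case*, preprint.

[BCGP] G. Boxer, F. Calegari, T. Gee, V. Pilloni, *Modularity theorems for abelian surfaces*, arXiv:2502.20645.

[BL] J.-L. Brylinski, J.-P. Labesse, *Cohomologie d'intersection et fonctions $L$ de certaines variétés de Shimura*, Ann. Sci. ÉNS 17 (1984).

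[BLGGT] T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, *Potential automorphy and change of weight*, Ann. of Math. 179 (2014).

[BZ] I. N. Bernstein, A. V. Zelevinsky, *Representations of the group $\mathrm{GL}(n,F)$, where $F$ is a non-archimedean local field*, Russian Math. Surveys 31 (1976).

[Ca] A. Caraiani, *Local-global compatibility and the action of monodromy on nearby cycles*, Duke Math. J. 161 (2012); *Monodromy and local-global compatibility for $l=p$*, Algebra Number Theory 8 (2014).

[CHT] L. Clozel, M. Harris, R. Taylor, *Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations*, Publ. Math. IHÉS 108 (2008).

[CL] L. Clozel, J.-P. Labesse, *Changement de base pour les représentations cohomologiques de certains groupes unitaires*, Astérisque 257 (1999), Appendix A.

[CPS] J. Cogdell, I. Piatetski-Shapiro, *Converse theorems for $\mathrm{GL}_n$*, Publ. Math. IHÉS 79 (1994).

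[Di] L. Dieulefait, *Langlands base change for $\mathrm{GL}(2)$*, Ann. of Math. 176 (2012).

[FJ] M. Flensted-Jensen, *Discrete series for semisimple symmetric spaces*, Ann. of Math. 111 (1980).

[Fl] Y. Flicker, *On distinguished representations*, J. Reine Angew. Math. 418 (1991).

[Ge] D. Geraghty, *Modularity lifting theorems for ordinary Galois representations*, Math. Ann. 373 (2019).

[HT] M. Harris, R. Taylor, *The geometry and cohomology of some simple Shimura varieties*, Ann. of Math. Studies 151, 2001.

[J] H. Jacquet, *Archimedean Rankin–Selberg integrals*, Contemp. Math. 489 (2009).

[JPSS] H. Jacquet, I. Piatetski-Shapiro, J. Shalika, *Rankin–Selberg convolutions*, Amer. J. Math. 105 (1983).

[JS] H. Jacquet, J. Shalika, *On Euler products and the classification of automorphic representations*, I, II, Amer. J. Math. 103 (1981).

[Ka] P. Kassaei, *Modularity lifting in parallel weight one*, J. Amer. Math. Soc. 26 (2013).

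[KK] F. Kassel, T. Kobayashi, *Poincaré series for non-Riemannian locally symmetric spaces*, Adv. Math. 287 (2016).

[KLS] C. Khare, M. Larsen, G. Savin, *Functoriality and the inverse Galois problem*, Compos. Math. 144 (2008).

[KW] C. Khare, J.-P. Wintenberger, *Serre's modularity conjecture*, I, II, Invent. Math. 178 (2009).

[LLHLM] D. Le, B. V. Le Hung, B. Levin, S. Morra, *Local models for Galois deformation rings and applications*, Invent. Math. 231 (2023).

[Ma] B. Mazur, *Modular curves and the Eisenstein ideal*, Publ. Math. IHÉS 47 (1977).

[Ne] J. Nekovář, *Eichler–Shimura relations and semisimplicity of étale cohomology of quaternionic Shimura varieties*, Ann. Sci. ÉNS 51 (2018).

[NT] J. Newton, J. Thorne, *Symmetric power functoriality for Hilbert modular forms*, arXiv:2212.03595.

[Ra] D. Ramakrishnan, *Modularity of the Rankin–Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$*, Ann. of Math. 152 (2000).

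[Ta] R. Taylor, *Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations, II*, Publ. Math. IHÉS 108 (2008).

[Th1] J. Thorne, *On the automorphy of $l$-adic Galois representations with small residual image*, J. Inst. Math. Jussieu 11 (2012).

[Th2] J. Thorne, *A 2-adic automorphy lifting theorem for unitary groups over CM fields*, Math. Z. 285 (2017).

[Wa] A. Wagner, *Collineation groups generated by homologies of order greater than 2*, Geom. Dedicata 7 (1978).

[ZS] A. Zalesskii, V. Serezhkin, *Finite linear groups generated by reflections*, Math. USSR Izv. 17 (1981).
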